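\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Thmint}{Theorem}
\renewcommand{\theThmint}{\Alph{Thmint}}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}

\title[A factor without proper irreducible subfactors]{A type II$_1$ factor without proper irreducible subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct, in ZFC, a group factor of type II$_1$ and density character $\aleph_1$ whose only von Neumann subalgebra with trivial relative commutant is the factor itself. In particular, a type II$_1$ factor need not contain an irreducible injective subfactor, separable or not. The group is an iterated small cancellation quotient of amalgams, with relations prescribed by Moore's oscillation function. To reach subalgebras that do not come from subgroups, we compute the effect of a single relation on the trace.
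\end{abstract}
\maketitle

\section{Introduction}
A von Neumann subalgebra $N$ of a factor $M$ is called {\it irreducible} if $N'\cap M=\C$. Such an $N$ is automatically a factor. By the bicommutant theorem, a type I factor has no irreducible subfactor other than itself. Murray and von Neumann \cite{MvN} found proper irreducible subfactors in certain continuous factors, and asked in their Problem 10 whether the relative bicommutant theorem fails in every continuous factor. This was confirmed by Fuglede--Kadison \cite{FK} in type II and by Connes \cite{Con} in type III. See the introduction of \cite{Pop21} for this history.

This paper concerns the stronger form of the question: {\it does every type II$_1$ factor contain a proper irreducible subfactor?} A closely related question is whether it always contains an irreducible injective subfactor.

The argument of Fuglede and Kadison does not decide this. They asked whether their examples, the maximal hyperfinite subfactors, are always irreducible, and Popa showed that they are not \cite{Pop83b}. For factors with separable predual, both questions have positive answers. Indeed, every separable type II$_1$ factor contains an irreducible hyperfinite subfactor, by Popa's theorem \cite{Pop81}. After work of Longo \cite{Lon} and Popa on the type III case, this theorem was extended to all separable continuous factors in \cite{Pop21}. These proofs use separability in an essential way, and to our knowledge both questions have remained undecided without it. Ultrapowers are not counterexamples to the first one. They have no separable irreducible subfactors, but $N^\omega\subset M^\omega$ is irreducible whenever $N\subset M$ is.

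We answer both questions in the negative, at the smallest possible density character and without additional axioms.

\begin{Thmint}[Theorem \ref{Thm:main}]\label{Thmint:main}
Every countable group without elements of order two embeds into an ICC group $G$ of cardinality $\aleph_1$ with the following property: if $N\subset L(G)$ is a von Neumann subalgebra and $N'\cap L(G)=\C$, then $N=L(G)$.
\end{Thmint}

\begin{Thmint}[Corollary \ref{Cor:main}]\label{Thmint:cor}
There is a type II$_1$ factor $M$ of density character $\aleph_1$ with the following properties.
\begin{enumerate}[\upshape(1)]
\item No amplification $M^t$, $0<t<\infty$, has a proper irreducible subfactor.
\item Every injective von Neumann subalgebra of $M$ has a non-trivial relative commutant.
\item If $N\subset M$ is a von Neumann subalgebra and $p$ is a minimal projection of $N'\cap M$, then $Np=pMp$.
\end{enumerate}
\end{Thmint}

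The closest earlier results exclude irreducible subfactors of special kinds. Vaes \cite{Vae} constructed type II$_1$ factors without proper irreducible subfactors of finite index. Fern\'andez Quero, Ioana and Tan \cite{FIT} constructed type II$_1$ factors whose regular subalgebras are all finite dimensional or of finite index. These factors are separable, so they still have proper irreducible subfactors. In the non-separable case, Popa \cite{Pop83a} and Suzuki \cite{Suz} used exhaustions of a group by malnormal subgroups to exclude tensor decompositions and diffuse regular abelian subalgebras. We also use such a chain, but we must deal with subalgebras on which nothing is assumed beyond irreducibility.

The construction of $G$ follows Shelah's construction of J\'onsson groups \cite{She}, in the form given by Po\'or--Rinot \cite{PR}. A subadditive function organizes a transfinite sequence of amalgams, and a colouring of pairs of ordinals chooses small cancellation relations. We depart from their scheme in two ways. First, an infinite ICC malnormal subgroup generates an irreducible subfactor, so at every second step we add a generator that commutes with all earlier ones. Second, the absence of subgroups says little about subalgebras. Using Moore's oscillation theorem \cite{Moo}, we arrange that one relation between two finite sets of generators can be switched on or off while all other short relations stay fixed. The resulting change in the trace of a long product is a sum of traces of products of Hilbert--Schmidt operators. Averaging over an irreducible subfactor $N$ isolates one term of this sum, and that term detects any element orthogonal to $N$.

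\subsection*{Organization of the paper}
Section \ref{section:pre} recalls the tools from group theory and set theory and constructs the colouring. In Section \ref{section:group}, we define $G$. In Section \ref{section:short}, we determine the short relations between two finite sets of generators. In Section \ref{section:switch}, we prove the switching property and the trace formula. Theorems \ref{Thmint:main} and \ref{Thmint:cor} are proved in Section \ref{section:main}.

\section{Preliminaries}\label{section:pre}
\subsection*{Notations}
\begin{itemize}
\item The unit of a group is $e$. Von Neumann subalgebras are unital.
\item We regard a group $G$ as a subset of $L(G)$, whose canonical trace is $\tau$. We put $\widehat y(g):=\tau(yg^{-1})$, $\supp y:=\{g:\widehat y(g)\ne0\}$ and $\|y\|_2:=\tau(y^*y)^{1/2}$. A {\it contraction} is an element of operator norm at most one.
\item We write $y\mapsto\check y$ for the linear $*$-anti-automorphism of $L(G)$ extending $g\mapsto g^{-1}$.
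\item An ordinal is identified with the set of smaller ordinals. It is {\it even} if it has the form $\beta+2k$, where $\beta$ is zero or a limit ordinal and $k<\omega$. Otherwise it is {\it odd}.
\item The set of $l$-element subsets of $\omega_1$ is $[\omega_1]^l$. We enumerate $a\in[\omega_1]^l$ as $a(0)<\dots<a(l-1)$, and write $a<b$ if $\max a<\min b$.
\end{itemize}

\subsection{Amalgams and small cancellation}\label{subsection:amalgam}
Let $F=P*_HQ$. A {\it letter} is an element of $(P\cup Q)\setminus H$. A sequence of letters is {\it reduced} if consecutive letters lie in different factors. Each $w\in F\setminus H$ is the product of a reduced sequence, whose length $|w|$ depends only on $w$. Elements of $H$ have length zero. We say that reduced sequences $(f_1,\dots,f_k)$ and $(f'_1,\dots,f'_k)$ {\it match} if there are $h_0,\dots,h_k\in H$ with
\[f'_i=h_{i-1}^{-1}f_ih_i\qquad(1\le i\le k).\]
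Two reduced sequences have the same product if and only if they match with $h_0=h_k=e$.

We also use the {\it conjugacy theorem} (\cite{LS}, Section IV.2). If two reduced sequences of positive even length have conjugate products, then one matches a cyclic permutation of the other, with $h_0=h_k$. An element of even length is shortest in its conjugacy class, and an element of odd length at least three has a shorter conjugate.

A reduced product $f_1\cdots f_k$ with $k\ge2$ is {\it weakly cyclically reduced} if $f_kf_1\notin H$. A set $\mathcal R$ of such elements is {\it symmetrized} if, for each $r\in\mathcal R$, it contains all weakly cyclically reduced conjugates of $r^{\pm1}$. An element $b$ is a {\it piece} if there are distinct $bc,bc'\in\mathcal R$ such that both products are semi-reduced, that is, the two letters meeting at the junction do not multiply into $H$. Condition $C'(\lambda)$ requires that $|b|<\lambda|bc|$ in this situation, and that $|r|>1/\lambda$ for all $r\in\mathcal R$.

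\begin{Thm}[\cite{LS}, Theorem V.11.2]\label{Thm:LS}
Let $\mathcal R$ be symmetrized and satisfy $C'(\lambda)$ with $\lambda\le1/6$. Every non-trivial element of the normal closure of $\mathcal R$ has a reduced factorization $w_1sw_2$ such that some $r\in\mathcal R$ of even length has a reduced factorization $r=st$ with $|s|>(1-3\lambda)|r|$.
\end{Thm}

\subsection{Countable ordinals}
We use two standard facts on a stationary set $S\subset\omega_1$. A map from $S$ to a countable set is constant on a stationary subset. By Fodor's lemma, the same holds for a map assigning to each $\beta\in S$ a finite subset of $\beta$. To {\it shrink} $S$ means to pass to a stationary subset.

By Todorcevic (\cite{Tod}, Section 3.2, the function $\bar\rho$), there is a map $\varrho\colon[\omega_1]^2\to\{1,2,\dots\}$ such that, for $\alpha<\beta<\gamma$,
\begin{gather*}
\varrho(\alpha,\gamma)\ne\varrho(\beta,\gamma),\qquad
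\varrho(\alpha,\gamma)\le\max\{\varrho(\alpha,\beta),\varrho(\beta,\gamma)\},\\
\varrho(\alpha,\beta)\le\max\{\varrho(\alpha,\gamma),\varrho(\beta,\gamma)\}.
\end{gather*}
We call
\[F_n(\gamma):=\{\gamma\}\cup\{\xi<\gamma:\varrho(\xi,\gamma)\le n\}\]
an {\it $n$-block}. We have $F_0(\gamma)=\{\gamma\}$ and $\bigcup_nF_n(\gamma)=\gamma+1$, and each increase of $n$ by one adds at most one ordinal. The two inequalities give
\begin{equation}\label{eq:coherent}
F_n(\xi)=F_n(\gamma)\cap(\xi+1)\qquad\text{for }\xi\in F_n(\gamma).
\end{equation}
Thus non-empty initial segments of $n$-blocks are $n$-blocks.

\subsection{A colouring that can be changed at one pair}
\begin{Thm}[Moore \cite{Moo}; Lemma 4.1 in the arXiv version]\label{Thm:Moore}
There is a map $\osc\colon[\omega_1]^2\to\omega$ with the following property. For every uncountable family of pairwise disjoint members of $[\omega_1]^l$ and every $n<\omega$, there are members $a,b_0,\dots,b_n$ such that $a<b_t$ and
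\[\osc(a(i),b_t(k))=\osc(a(i),b_0(k))+t\qquad(i,k<l,\ t\le n).\]
\end{Thm}

In the next lemma, we single out one pair by the familiar device of labelling ordinals with distinct reals.

\begin{Lem}\label{Lem:colour}
There is a map $c\colon[\omega_1]^2\to\omega$ such that each $[\omega_1]^l$ is a countable union of families $\mathcal A$ with the following property. For all $p,q<l$ and $j<\omega$, there is $j_*<\omega$ such that every uncountable pairwise disjoint subfamily of $\mathcal A$ contains $a,b,b'$ with $a<b$, $a<b'$ and
\begin{enumerate}[\upshape(1)]
\item $c(a(p),b(q))=j$ and $c(a(p),b'(q))=0$;
\item $c(a(i),b(k))=c(a(i),b'(k))\le j_*$ whenever $(i,k)\ne(p,q)$.
\end{enumerate}
\end{Lem}
\begin{proof}
Fix distinct $\chi_\alpha\in\{0,1\}^\omega$ for $\alpha<\omega_1$. Consider the countably many triples $(\sigma,\sigma',j)$, where $\sigma,\sigma'$ are finite binary strings and $j<\omega$. Choose a map $\varphi$ on $\omega$, whose values are triples or a blank symbol, with the following property. For each triple and each $d\ge1$, there is $s$ such that $\varphi$ equals this triple on $[s,s+d)$ and is blank on $[s+d,s+2d)$.

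For $\alpha<\beta$, let $\nu$ be the $2$-adic valuation of $1+\osc(\alpha,\beta)$. Put $c(\alpha,\beta):=j$ if $\varphi(\nu)=(\sigma,\sigma',j)$, $\chi_\alpha$ extends $\sigma$, and $\chi_\beta$ extends $\sigma'$. Otherwise put $c(\alpha,\beta):=0$.

For distinct strings $\sigma_0,\dots,\sigma_{l-1}$ of equal length, let $\mathcal A$ consist of all $a$ such that $\chi_{a(i)}$ extends $\sigma_i$ for every $i$. These families cover $[\omega_1]^l$. Given $p,q,j$, take $d$ with $2^d>l^2$, and take $s$ as above for $(\sigma_p,\sigma_q,j)$ and $d$. Let $j_*$ bound the last coordinates of the triples $\varphi(\nu)$ with $\nu<s$.

Apply Theorem \ref{Thm:Moore} to the given subfamily with $n=2^{s+2d}$, and put $o_{ik}:=1+\osc(a(i),b_0(k))$. There are $2^d$ numbers $t<2^{s+d}$ for which $2^s$ divides $o_{pq}+t$. Each $(i,k)$ has $2^{s+d}\mid o_{ik}+t$ for at most one of them. So we can choose $t$ among them such that no $o_{ik}+t$ is divisible by $2^{s+d}$. Likewise, choose $t'<2^{s+2d}$ such that $2^{s+d}\mid o_{pq}+t'$ and no $o_{ik}+t'$ is divisible by $2^{s+2d}$.

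Put $b:=b_t$ and $b':=b_{t'}$. Then (1) holds. As $t\equiv t'\pmod{2^s}$, the valuations of $o_{ik}+t$ and $o_{ik}+t'$ are either equal and less than $s$, or both in $[s,s+2d)$. In the second case both colours vanish unless $(i,k)=(p,q)$. This proves (2).
\end{proof}
We fix $\varrho$ and $c$ for the rest of the paper.

\section{Iterated amalgams and their basic properties}\label{section:group}
An {\it involution} is an element of order two. Suppose that $P$ has no involutions and that $H\subset P$ is {\it malnormal}, that is, $H\cap vHv^{-1}=\{e\}$ for all $v\in P\setminus H$. Then, for $v\in P\setminus H$ and $h,h'\in H$,
\begin{equation}\label{eq:mal}
h^{-1}vh'=v\ \Longrightarrow\ h=h'=e,\qquad\text{and}\qquad h^{-1}vh'\ne v^{-1}.
\end{equation}
The first assertion is malnormality. If $h^{-1}vh'=v^{-1}$, then taking inverses and substituting gives $(hh')^{-1}v(h'h)=v$. Hence $h'=h^{-1}$ and $(h^{-1}v)^2=e$, which is impossible.

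Throughout the paper, $m:=20500$.

\begin{Def}
A sequence $(u_1,\dots,u_m)$ in a group is {\it aperiodic} if the $2m$ cyclic permutations of $(u_1,\dots,u_m)$ and $(u_m^{-1},\dots,u_1^{-1})$ have pairwise distinct initial segments of length $404$. We put
\[R(v;u_1,\dots,u_m):=vu_1v^{-1}u_2\,vu_3v^{-1}u_4\cdots vu_{m-1}v^{-1}u_m.\]
The {\it readings} of this word are the $4m$ cyclic permutations of its sequence of $2m$ letters and of the inverse sequence. They are indexed by a starting position and a direction.
\end{Def}

Let $(\epsilon_1,\dots,\epsilon_m)$ be the concatenation, over $j=2,\dots,201$, of one entry $+1$ followed by $j$ entries $-1$. Any $404$ cyclically consecutive entries include two entries $+1$, and the gap between the first two determines the position. They also include two consecutive entries $-1$, which never happens in $(-\epsilon_m,\dots,-\epsilon_1)$. Consequently, for any subgroup $C$ and any element $u$ of a group,
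\begin{equation}\label{eq:aper}
CuC\ne Cu^{-1}C,\quad u_i\in Cu^{\epsilon_i}C\quad\Longrightarrow\quad(u_1,\dots,u_m)\text{ is aperiodic}.
\end{equation}

The next lemma is a variant of the amalgamation lemmas of Shelah and Hesse \cite{She} and Po\'or--Rinot (\cite{PR}, Section 3), and the proof follows theirs. We need a different relator, because the alternation of $v$ and $v^{-1}$ will provide positivity in Lemma \ref{Lem:formula}.

\begin{Lem}\label{Lem:amalgam}
Let $F=P*_HQ$, where $P,Q$ have no involutions and $H$ is malnormal in $P$. Let $\mathcal N$ be either trivial or the normal closure of $r=R(v;u_1,\dots,u_m)$, where $v\in P\setminus H$ and $(u_i)$ is an aperiodic sequence in $Q\setminus H$.
\begin{enumerate}[\upshape(1)]
\item A non-trivial element of $\mathcal N$ of length at most $2m$ is conjugate to $r^{\pm1}$, and so has length $2m$. In particular, $P$ and $Q$ embed into $F/\mathcal N$ with intersection $H$.
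\item The group $F/\mathcal N$ has no involutions, and $Q$ is malnormal in it.
\end{enumerate}
\end{Lem}
\begin{proof}
We treat the case with a relator. For trivial $\mathcal N$, both arguments for (2) end as soon as they produce a non-trivial element of $\mathcal N$.

Suppose that the initial segments of length $810$ of two readings match. By \eqref{eq:mal}, every $h_i$ adjacent to a letter $v^{\pm1}$ is trivial. Hence $404$ consecutive letters $u_i^{\pm1}$ agree. Aperiodicity then gives:
\begin{itemize}
\item[$(*)$] the two readings have the same starting position and direction, and all $h_i$ are trivial.
\end{itemize}
Let $\mathcal R$ be the symmetrized set generated by $r$. Suppose that $r',r''\in\mathcal R$ have semi-reduced factorizations beginning with the same reduced product $f_1\cdots f_k$, where $k\ge812$. Then $f_1^{-1}r'f_1$ and $f_1^{-1}r''f_1$ have even length, and both begin with $f_2\cdots f_{k-1}$. By the conjugacy theorem, each is an $H$-conjugate of the product of a reading. By $(*)$, the readings and the conjugating elements coincide, so $r'=r''$. Thus pieces have length at most $811$, and $\mathcal R$ satisfies $C'(1/40)$. By Theorem \ref{Thm:LS}, a reduced sequence representing a non-trivial element of $\mathcal N$ has a {\it long segment}: more than $9m/5$ consecutive letters that match a segment of a reading.

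(1): Let $w\in\mathcal N\setminus\{e\}$ with $|w|\le2m$. Write $w=w_1sw_2$ and $r'=st\in\mathcal R$ as in Theorem \ref{Thm:LS}. Then $w_1t^{-1}w_2\in\mathcal N$ has length less than $2m/5$, so it is trivial. Hence $w=w_1r'w_1^{-1}$.

(2): Observe that $m+1$ consecutive letters matching a segment of a reading can be replaced, modulo $\mathcal N$, by $m-1$ letters.

Let $w\in F$ be shortest among the elements whose image is an involution. Then $|w|$ is positive and even, so $w^2\in\mathcal N$ is non-trivial and has a long segment. If $|w|>m$, the observation shortens a cyclic permutation of $w$. So $|w|\le m$. By (1), $|w|=m$ and the letters of $w^2$ match a reading. This reading matches its own shift by $m$ places, contrary to $(*)$.

Now let $w$ be shortest among the elements whose image $\bar w$ satisfies $\bar w\notin Q$ and $\bar wq\bar w^{-1}=q'$ for some $q,q'\in Q\setminus\{e\}$. Then $w$ begins and ends with letters from $P$. As $H$ is malnormal in $P$, there is a reduced expression
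\[wqw^{-1}=f_1\cdots f_j\,f\,f_j^{-1}\cdots f_1^{-1}\notin Q,\]
where $f_1\cdots f_j$ is $w$ if $q\notin H$, and is $w$ without its last letter if $q\in H$. Thus $q'^{-1}wqw^{-1}\in\mathcal N$ is non-trivial and has a long segment. After discarding at most one letter, we may regard this segment as part of the displayed expression. By minimality, at most $m$ of its letters lie on either side of $f$. Hence it contains $f$ and at least $810$ letters on each side. The first $810$ letters of $(f_j^{-1},f_{j-1}^{-1},\dots)$ therefore match segments of two readings of opposite directions, contrary to $(*)$.
\end{proof}

We now fix a countable group $\Lambda$ without involutions. We construct an increasing chain $(G_\beta)_{\beta<\omega_1}$ of countable groups, where $G_\beta$ is generated by $\Lambda$ and elements $x_\xi$, $\xi<\beta$. For a set $b$ of ordinals, write
\[G[b]:=\langle\Lambda,\ x_\xi:\xi\in b\rangle,\qquad K_{\gamma,n}:=G[F_n(\gamma)],\qquad H_{\gamma,n}:=G[F_n(\gamma)\cap\gamma].\]
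For $g\notin\Lambda$, let $\deg g$ be the ordinal $\xi$ with $g\in G_{\xi+1}\setminus G_\xi$.

An {\it instruction of level $n$} is a tuple $(n,V,U_1,\dots,U_m)$, where $V$ and the $U_i$ are group words in variables $X_0,X_1,\dots$ with coefficients in $\Lambda$. Number all instructions by the positive integers. To {\it evaluate} a word at a block $b$, we substitute $x_{b(i)}$ for $X_i$ if $i<|b|$, and $e$ otherwise.

Set $G_0:=\Lambda$ and take unions at limit ordinals. For even $\gamma$, set $G_{\gamma+1}:=G_\gamma\times\langle x_\gamma\rangle$, with $x_\gamma$ of infinite order.

For odd $\gamma$, the subgroups $H_{\gamma,k}$ are already defined and exhaust $G_\gamma$. We construct the groups $K_{\gamma,k}$ recursively, starting from $K_{\gamma,0}:=\Lambda*\langle x_\gamma\rangle$ with $x_\gamma$ of infinite order. If $F_k(\gamma)=F_{k-1}(\gamma)$, nothing changes at step $k$. Otherwise, let $\alpha$ be the unique ordinal below $\gamma$ with $\varrho(\alpha,\gamma)=k$. We call $(\alpha,\gamma)$ {\it active} if the following conditions hold.
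\begin{itemize}
\item The colour $c(\alpha,\gamma)$ is the number of an instruction $(n,V,U_1,\dots,U_m)$ with $n<k$.
\item The value $v\in K_{\gamma,n}$ of $V$ at $F_n(\gamma)$ is not in $H_{\gamma,n}$.
\item The values $u_i$ of the $U_i$ at $F_n(\alpha)$ all have degree $\alpha$ and form an aperiodic sequence.
\end{itemize}
In this case, put $r_{\alpha,\gamma}:=R(v;u_1,\dots,u_m)$. Define
\begin{equation}\label{eq:step}
K_{\gamma,k}:=\big(K_{\gamma,k-1}*_{H_{\gamma,k-1}}H_{\gamma,k}\big)/\mathcal N,
\end{equation}
where $\mathcal N$ is the normal closure of $r_{\alpha,\gamma}$ if $(\alpha,\gamma)$ is active, and is trivial otherwise. Finally, put $G_{\gamma+1}:=\bigcup_kK_{\gamma,k}$ and $G:=\bigcup_{\beta<\omega_1}G_\beta$.

\begin{Lem}\label{Lem:basic}
All the natural maps in this construction are injective, and the following statements hold.
\begin{enumerate}[\upshape(1)]
\item The group $G$ has no involutions. For odd $\gamma$, $G_\gamma$ is malnormal in $G_{\gamma+1}$.
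\item For a block $b$ and an ordinal $\xi<\omega_1$, we have $G[b]\cap G_\xi=G[b\cap\xi]$. In particular, elements of $G[b]\setminus\Lambda$ have degree in $b$.
\item For a block $b$, the group $G[b]$ is finitely presented relative to $\Lambda$ on the generators $x_\xi$, $\xi\in b$.
\item The group $G$ is ICC and has cardinality $\aleph_1$.
\end{enumerate}
\end{Lem}
\begin{proof}
We prove injectivity and (1)--(3) along the construction. Even steps and limit steps are immediate. Let $\gamma$ be odd, and consider step \eqref{eq:step}. For an active pair, we have $u_i\in H_{\gamma,k}$ by \eqref{eq:coherent}. We have $u_i\notin H_{\gamma,k-1}$ by (2), since $\deg u_i\notin F_{k-1}(\gamma)$. By induction on $k$, we also have $v\in K_{\gamma,k-1}\setminus H_{\gamma,k-1}$, and Lemma \ref{Lem:amalgam} applies. It shows that both factors embed into $K_{\gamma,k}$ with intersection $H_{\gamma,k-1}$, that $K_{\gamma,k}$ has no involutions, and that $H_{\gamma,k}$ is malnormal in it.

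This gives (1) and $K_{\gamma,n}\cap G_\gamma=H_{\gamma,n}$. The latter implies (2), because $F_n(\gamma)\cap\gamma$ is a block or is empty. Relative presentations of the two factors in \eqref{eq:step}, together with at most one relator, give a relative presentation of $K_{\gamma,k}$. This proves (3).

For $g\ne e$, choose an odd $\gamma$ with $g\in G_\gamma$. The elements $x_\gamma^kgx_\gamma^{-k}$ are distinct by (1), so $G$ is ICC. The chain $(G_\beta)$ is strictly increasing, so $|G|=\aleph_1$.
\end{proof}

Let $Z_\beta$ be the free abelian group generated by the $x_\xi$ with $\xi\ge\beta$ even. Put
\[D_\beta:=G_\beta Z_\beta=G_\beta\times Z_\beta.\]
These subgroups increase with $\beta$. By successively removing even generators of highest index, we can write each $g\notin D_0$ uniquely as
\[g=vz,\qquad v\in G_{\gamma+1}\setminus G_\gamma,\quad z\in Z_\gamma,\quad\gamma\text{ odd}.\]
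We call $\hgt g:=\gamma$ the {\it height} of $g$. We have $g\notin D_\beta$ if and only if $\hgt g\ge\beta$. If $g\in G[b]$ for a block $b$, then $\gamma\in b$, $v\in G[b]$, and $z$ involves only generators indexed by $b$.

Applying \eqref{eq:mal} in the first coordinate of $G_{\gamma+1}\times Z_\gamma$, we obtain, for $g\notin D_\beta$ and $d,d'\in D_\beta$,
\begin{equation}\label{eq:unique}
d^{-1}gd'=g\iff d=d'\in Z_{\hgt g},\qquad\text{and}\qquad d^{-1}gd'\ne g^{-1}.
\end{equation}

\section{Short relations between two blocks}\label{section:short}
We first examine a single odd step.

\begin{Lem}\label{Lem:top}
Let $\gamma$ be odd. Let $v_1,\dots,v_k\in K_{\gamma,n}\setminus H_{\gamma,n}$ and $p_1,\dots,p_k\in G_\gamma$, where $1\le k\le m$ and $p_1,\dots,p_{k-1}\notin H_{\gamma,n}$. Suppose that $v_1p_1\cdots v_kp_k=e$. Then $k=m$, and there is an active pair $(\alpha,\gamma)$ with $l:=\varrho(\alpha,\gamma)>n$ such that
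\begin{enumerate}[\upshape(1)]
\item all $p_i$ lie in $H_{\gamma,l}\setminus H_{\gamma,l-1}$;
\item $(v_1,p_1,\dots,v_m,p_m)$ matches a reading of $r_{\alpha,\gamma}$ over $H_{\gamma,l-1}$, with $h_0=h_{2m}$.
\end{enumerate}
\end{Lem}
\begin{proof}
We use induction on $k$. The case $k=1$ cannot occur, since $K_{\gamma,n}\cap G_\gamma=H_{\gamma,n}$. Let $k\ge2$, and let $l>n$ be least with $p_1,\dots,p_{k-1}\in H_{\gamma,l}$. Then $p_k\in K_{\gamma,l}\cap G_\gamma=H_{\gamma,l}$.

Cut $v_1p_1\cdots p_{k-1}v_k$ at those $p_i$ that are not in $H_{\gamma,l-1}$. The resulting segments lie in $K_{\gamma,l-1}$. Each contains fewer than $k$ of the $v_i$, so by induction none lies in $G_\gamma$. We obtain a reduced word of length at least three in the amalgam in \eqref{eq:step} at step $l$. Its product with $p_k$ is a non-trivial element of $\mathcal N$ of length at most $2k$. By Lemma \ref{Lem:amalgam}, this length is $2m$, which forces $k=m$ and (1). The same lemma and the conjugacy theorem give (2).
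\end{proof}

Taking $k=2$, we see that, for $v,v'\in K_{\gamma,n}\setminus H_{\gamma,n}$ and $h,h'\in G_\gamma$,
\begin{equation}\label{eq:pure}
v'=h^{-1}vh'\quad\Longrightarrow\quad h,h'\in H_{\gamma,n}.
\end{equation}

Now let $a,b$ be $n$-blocks. By \eqref{eq:coherent}, $\Delta:=a\cap b$ is an initial segment of both. Assume that $a\setminus\Delta$ and $b\setminus\Delta$ are non-empty and that $a<b\setminus\Delta$. Put
\[A:=G[a],\quad B:=G[b],\quad C:=G[\Delta],\quad Z:=\langle x_\xi:\xi\in b\setminus\Delta\text{ even}\rangle,\quad D:=C\times Z.\]
Since $AZ=A\times Z$ in $G$, we have a natural homomorphism
\begin{equation}\label{eq:model}
\pi\colon\Gamma:=(A\times Z)*_DB\longrightarrow G,
\end{equation}
which is injective on both factors. The set $A\setminus C$ consists of the elements of $A$ with degree in $a\setminus\Delta$. The set $B\setminus D$ consists of the elements of $B$ with height in $b\setminus\Delta$.

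\begin{Prop}\label{Prop:short}
The kernel of $\pi$ contains no non-trivial element of length less than $2m$. Suppose that
\[w=q_1p_1\cdots q_mp_m\in\ker\pi,\qquad q_i\in B\setminus D,\quad p_i\in A\setminus C.\]
Then $(\alpha,\gamma):=(\deg p_1,\hgt q_1)$ is active. If its instruction has level at most $n$, then $r_{\alpha,\gamma}$ is a word with letters in $A$ and $B$, and $w$ is conjugate in $\Gamma$ to $r_{\alpha,\gamma}^{\pm1}$.
\end{Prop}
\begin{proof}
A shortest non-trivial element of $\ker\pi$ has even length. Up to conjugacy, it has the form $w=q_1p_1\cdots q_kp_k$ with $q_i\in B\setminus D$ and $p_i\in A\setminus C$. It therefore suffices to consider such a shortest element with $k\le m$, and to show that $k=m$ and that the stated conclusions hold.

Let $\gamma:=\max_i\hgt q_i$. Write $q_i=q_i'z_i$ with $q'_i\in K_{\gamma,n}$ and $z_i\in Z\cap Z_\gamma$. In $\Gamma$, the $z_i$ commute with all $q'_j$ and $p_j$. Since $G_{\gamma+1}\cap Z_\gamma=\{e\}$, their product is trivial. So we may replace $q_i$ by $q_i'$ without changing $w$ or the heights.

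After a cyclic permutation, $w=v_1P_1\cdots v_jP_j$, where $v_1,\dots,v_j$ are the letters of height $\gamma$. Each $P_i$ is a reduced word that begins and ends in $A\setminus C$, and $\pi(P_i)\in G_\gamma$. Suppose that $j\ge2$ and $\pi(P_i)=q\in H_{\gamma,n}\subset B$. Then $P_iq^{-1}$ is a non-trivial element of $\ker\pi$ shorter than $w$, a contradiction. So Lemma \ref{Lem:top} applies. It gives $j=k=m$, and hence $v_i=q_i$ and $P_i=p_i$. Let $(\alpha,\gamma)$ and $l$ be as in that lemma.

Put $\alpha':=\deg p_1$. As $p_1\in H_{\gamma,l}$, we have $\alpha'\in F_l(\gamma)$. If $\alpha'\ne\alpha$, then $\alpha'\in F_{l-1}(\gamma)$, and so
\[p_1\in G[F_n(\alpha')]\subset G[F_{l-1}(\alpha')]\subset H_{\gamma,l-1}.\]
This contradicts Lemma \ref{Lem:top} (1). Thus $\alpha=\deg p_1$.

If the instruction has level at most $n$, then the letters of $r_{\alpha,\gamma}$ satisfy $v\in K_{\gamma,n}\setminus H_{\gamma,n}$ and $u_i\in A$. By \eqref{eq:pure}, all elements $h_i$ in the matching of Lemma \ref{Lem:top} (2) lie in $H_{\gamma,n}\subset B$. Each of the $2m$ matching equations is now a relation of length at most four in $\Gamma$. By the first assertion, it holds in $\Gamma$. Multiplying these equations gives the conjugacy.
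\end{proof}

\section{Switching a relation and the trace formula}\label{section:switch}
\begin{Def}
A {\it uniform family} is a family $(b_\beta)_{\beta\in S}$ of $n$-blocks, for a fixed $n$, indexed by a stationary set of limit ordinals and satisfying the following conditions.
\begin{itemize}
\item The set $\Delta:=b_\beta\cap\beta$ does not depend on $\beta$, and $b_\beta\ne\Delta$.
\item For $\beta<\beta'$ in $S$, we have $b_\beta\subset\beta'$.
\item The blocks have the same size. The increasing bijections $b_\beta\to b_{\beta'}$ preserve parity and $\varrho$, and induce isomorphisms $G[b_\beta]\to G[b_{\beta'}]$ that fix $\Lambda$ pointwise.
\end{itemize}
Elements $y_\beta\in\C[G[b_\beta]]$, $\beta\in S$, are {\it compatible} if they correspond to each other under these isomorphisms.
\end{Def}

By Lemma \ref{Lem:basic} (3), blocks have only countably many types in the sense of the third condition. So any family of blocks $b_\beta\not\subset\beta$, indexed by a stationary set, becomes uniform after shrinking. For the second condition, we intersect with the closed unbounded set of ordinals closed under $\beta\mapsto\max b_\beta$. Moreover, every finite set of countable ordinals lies in a block. Hence, given finitely many families $(y_\beta)_{\beta\in S}$ in $\mathbb Q(i)[G]$, we can shrink $S$ and find a uniform family for which they are all compatible. We can also require that $G[\Delta]$ contain a prescribed finite subset of $G$.

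For the rest of this section, fix a uniform family and compatible group elements $g_\beta\in G[b_\beta]\setminus D_\beta$. For $\beta<\beta'$ in $S$, the blocks $a=b_\beta$ and $b=b_{\beta'}$ define an amalgam \eqref{eq:model}. By uniformity, we may identify all these amalgams with a single group $\Gamma$. Only the homomorphism
\[\pi_{\beta,\beta'}\colon\Gamma\to G\]
depends on the pair. Let $u\in A$ be the copy of $g_\beta$. Write the copy of $g_{\beta'}$ in $B$ as $vz_*$, where $\gamma=\hgt g_{\beta'}$, $v\in G_{\gamma+1}$ and $z_*\in Z\cap Z_\gamma$. For $1\le i\le m$, put
\[k_{2i-1}:=v^{(-1)^{i-1}},\qquad k_{2i}:=u^{\epsilon_i}.\]
For $t=(t_1,\dots,t_{2m})\in C^{2m}$, define
\[r(t):=k_1t_1k_2t_2\cdots k_{2m}t_{2m}=R(v;\,t_1u^{\epsilon_1}t_2,\dots,t_{2m-1}u^{\epsilon_m}t_{2m})\in\Gamma.\]
The sequence on the right is aperiodic, by \eqref{eq:aper} and \eqref{eq:unique}. Let $\tau_t$ be the linear functional on $\C[\Gamma]$ that equals $1$ on the conjugates of $r(t)^{\pm1}$ and $0$ on all other group elements.

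\begin{Prop}\label{Prop:switch}
For every $t\in C^{2m}$, there are $\beta,\beta',\beta''\in S$ with $\beta<\beta'$ and $\beta<\beta''$ such that
\[\tau_t(w)=\tau(\pi_{\beta,\beta'}(w))-\tau(\pi_{\beta,\beta''}(w))\]
for all $w=q_1p_1\cdots q_mp_m$ with $q_i\in B$ and $p_i\in A$.
\end{Prop}
\begin{proof}
Let $p$ and $q$ be the positions of $\deg g_\beta$ and $\hgt g_\beta$ in $b_\beta\setminus\Delta$. They do not depend on $\beta$. Choose an instruction of level $n$ whose words represent $v$ and the elements $t_{2i-1}u^{\epsilon_i}t_{2i}$, and let $j$ be its number.

Shrink $S$ so that all the sets $b_\beta\setminus\Delta$ lie in one family $\mathcal A$ of Lemma \ref{Lem:colour}. Take $j_*$ for $p,q,j$. Let $n'\ge n$ bound the levels of the instructions numbered $1,\dots,j_*$. Shrink $S$ again so that the larger blocks $F_{n'}(\max b_\beta)$ form a uniform family, with amalgam $\Gamma'$. Now apply Lemma \ref{Lem:colour} to the sets $b_\beta\setminus\Delta$, obtaining indices $\beta,\beta',\beta''$.

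For $(\beta,\beta')$, the pair of ordinals at positions $(p,q)$ is active, with relator $r(t)$. Here the condition $n<\varrho(\alpha,\gamma)$ holds because $\alpha\notin b_{\beta'}$. For $(\beta,\beta'')$, the corresponding pair has colour $0$ and is not active. We check the formula in three cases.

Suppose first that some $q_i$ or $p_i$ lies in $D$. Then $|w|<2m$, so $\tau_t(w)=0$. By Proposition \ref{Prop:short}, each of the two images of $w$ is trivial exactly when $w=e$.

Suppose next that the expression for $w$ is reduced and that $(\deg p_1,\hgt q_1)$ has positions $(p,q)$. By Proposition \ref{Prop:short}, $\pi_{\beta,\beta''}(w)\ne e$, and $\pi_{\beta,\beta'}(w)=e$ exactly when $\tau_t(w)=1$.

Finally, suppose that the expression is reduced and the positions are not $(p,q)$. Matching over $D$ preserves the degrees of letters from $A$ and the heights of letters from $B$. So $\tau_t(w)=0$ by the conjugacy theorem. The expression remains reduced in $\Gamma'$. If one of the two images of $w$ is trivial, Proposition \ref{Prop:short} for $\Gamma'$ shows that $w$ is conjugate in $\Gamma'$ to the relator at these positions or to its inverse. For the other image, the pair at the same positions carries the same instruction, of level at most $n'$. By uniformity of the larger blocks, this pair is also active and defines the same element of $\Gamma'$. Hence the other image of $w$ is trivial too.
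\end{proof}

We next express $\tau_t$ through operators on $\ell^2(D)$. Write $Z=Z^-\times Z^+$, according to whether the index of a generator is below or above $\gamma$, and put $D^-:=C\times Z^-$. Consider the semifinite von Neumann algebra
\[\mathcal M:=\mathbb B(\ell^2(D^-))\mathbin{\bar\otimes}L(Z^+),\qquad\Tr X:=\sum_{d\in D^-}X(d,d).\]
For $y\in\C[\Gamma]$ and an element $k\in\Gamma$ commuting with $Z^+$, define $[y|k]\in\mathcal M$ by
\[[y|k](d,d'):=\widehat y(d^{-1}kd').\]
This is a submatrix of the convolution operator of $y$, so $\|[y|k]\|\le\|y\|$. By \eqref{eq:unique},
\begin{equation}\label{eq:HS}
\big\|[y|v^{\pm1}]\big\|_{L^2(\Tr)}\le\|y\|_2\quad(y\in\C[B]),\qquad
\big\|[y|u^{\pm1}]\big\|\le\|y\|_2\quad(y\in\C[A]).
\end{equation}
For the second inequality, note that $[y|u^{\pm1}]=X\otimes1$ on $\ell^2(C)\otimes\ell^2(Z)$, where the Hilbert--Schmidt norm of $X$ is at most $\|y\|_2$.

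For $\eta,\theta\in L(G)$, define
\[J(\eta,\theta)(h,h'):=\tau(\eta h'^{-1}\theta^*h)\qquad(h,h'\in C).\]
This is a submatrix of the operator $x\mapsto\eta x\theta^*$ on $\ell^2(G)$, so its norm is at most $\|\eta\|\|\theta\|$. We identify it with $J(\eta,\theta)\otimes1\in\mathcal M$. For $\eta\in\C[C]$ and $t_0\in C$, expanding the convolution gives
\begin{equation}\label{eq:mult}
[y\eta\,|\,kt_0]=[y|k]\,J(\eta,t_0).
\end{equation}

Let $\Sigma$ index the $2m$ readings of $r(t)$ that begin with $v^{\pm1}$, and let $\id\in\Sigma$ denote the given reading. The product of the reading $\sigma$ has the form
\[k_1^\sigma t_1^\sigma\cdots k_{2m}^\sigma t_{2m}^\sigma.\]
Here $k_i^\sigma=v^{\pm1}$ for odd $i$ and $k_i^\sigma=u^{\pm1}$ for even $i$. There is a permutation $i\mapsto\sigma(i)$, independent of $t$, such that $t_i^\sigma=t_{\sigma(i)}$ for forward readings and $t_i^\sigma=t_{\sigma(i)}^{-1}$ for backward readings. For a forward reading, $\sigma(1)$ is the starting position. For a backward reading, $\sigma(1)$ is even. Thus
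\begin{equation}\label{eq:moves}
\sigma(1)\ne1\qquad\text{for }\sigma\ne\id.
\end{equation}
For $\theta\in L(G)^{2m}$, put $\theta_i^\sigma:=\theta_{\sigma(i)}$ for forward readings and $\theta_i^\sigma:=\check\theta_{\sigma(i)}$ for backward readings.

Let $y=(y_\beta)$ be a compatible family. Let $Y_i$ be its copy in $\C[B]$ for odd $i$ and its copy in $\C[A]$ for even $i$, replaced by the adjoint when $k_i$ is $v^{-1}$ or $u^{-1}$. For $\eta,\theta\in L(G)^{2m}$, define
\[\Phi(y,\eta,\theta):=\sum_{\sigma\in\Sigma}\Tr\prod_{i=1}^{2m}\Big([Y_i|k_i^\sigma]\,J(\eta_i,\theta_i^\sigma)\Big).\]
Finally, let $E_\beta(y_\beta)$ be the set of $G_\beta$-components of all $d,d'\in D_\beta$ for which $d^{-1}g_\beta^{\pm1}d'\in\supp y_\beta\cup\supp y_\beta^*$. By \eqref{eq:unique}, this is a finite subset of $G_\beta$. It depends only on $\beta$, $g_\beta$ and $y_\beta$, and not on the blocks.

\begin{Lem}\label{Lem:formula}
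Let $y,y'$ be compatible families of contractions, and let all $\eta_i,\theta_i$ be contractions.
\begin{enumerate}[\upshape(1)]
\item If all $\eta_i,\theta_i$ lie in $\C[C]$, then
\[\Phi(y,\eta,\theta)=\sum_{t\in C^{2m}}\Big(\prod_i\overline{\widehat{\theta_i}(t_i)}\Big)\,\tau_t(Y_1\eta_1\cdots Y_{2m}\eta_{2m}).\]
\item We have $|\Phi(y,\eta,\theta)-\Phi(y',\eta,\theta)|\le4m^2\|y_\beta-y'_\beta\|_2$.
\item Suppose that $E_\beta(y_\beta)=E$ for all $\beta\in S$. Then $\Phi(y,\eta,\theta)$ is a sum of at most $2m|\supp y_\beta|^{2m}$ terms of the form
\[\mu\prod_{i=1}^{2m}J(\eta_i,\theta_i^\sigma)(h_i,h_i'),\qquad|\mu|\le1,\quad h_i,h_i'\in E,\]
where the data $\mu,\sigma,h_i,h'_i$ do not depend on $\eta,\theta$. The coefficients $\mu$ of the terms with $\sigma=\id$ and all $h_i=h_i'=e$ have a sum of modulus at least $|\widehat{y_\beta}(g_\beta)|^{2m}$.
\end{enumerate}
\end{Lem}
\begin{proof}
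(1): Take $f_i\in B$ for odd $i$ and $f_i\in A$ for even $i$. By the conjugacy theorem, $\tau_t(f_1\cdots f_{2m})=1$ if and only if there are a reading $\sigma\in\Sigma$, with letters $r_1,\dots,r_{2m}$, and elements $d_0,\dots,d_{2m}=d_0$ of $D$ such that $f_i=d_{i-1}^{-1}r_id_i$.

Suppose that $(\sigma,d_i)$ and $(\sigma',d_i')$ give the same tuple. Put $s_i:=d_id_i'^{-1}$, so that $r'_i=s_{i-1}^{-1}r_is_i$. For odd $i$, \eqref{eq:unique} gives $s_{i-1}=s_i\in Z^+$. For even $i$, both $r_i$ and $r_i'$ lie in $A$, so $s_{i-1}=s_i$ and $r_i=r_i'$. Aperiodicity gives $\sigma=\sigma'$. Conversely, multiplying all $d_i$ by one element of $Z^+$ does not change the tuple. So there is exactly one representation with $d_0\in D^-$.

Substituting $t_i^\sigma d_i$ for $d_i$ when $i$ is odd, we may write $f_i=d_{i-1}^{-1}k_i^\sigma t_i^\sigma d_i$ for all $i$. Therefore
\[\tau_t(Y_1\eta_1\cdots Y_{2m}\eta_{2m})=\sum_{\sigma\in\Sigma}\Tr\prod_{i=1}^{2m}[Y_i\eta_i\,|\,k_i^\sigma t_i^\sigma].\]
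Now use \eqref{eq:mult} and the conjugate linearity of $J$ in its second variable.

(2): Replace the $Y_i$ by the $Y_i'$ one at a time, and apply H\"older's inequality in $\mathcal M$. We estimate two of the odd-indexed matrices in $L^2(\Tr)$, including the one being replaced if its index is odd. We estimate all other factors in operator norm. By \eqref{eq:HS}, each replacement changes each of the $2m$ traces by at most $\|y_\beta-y'_\beta\|_2$.

(3): Expand the traces in matrix coefficients. Let the entry of the $i$-th factor $J$ be taken at $(h_iz_i,h_i'z_i)$, where $h_i,h_i'\in C$ and $z_i\in Z$. Put $h'_0:=h'_{2m}$ and $z_0:=z_{2m}\in Z^-$. The corresponding coefficient is
\[\mu=\prod_i\widehat{Y_i}(f_i),\qquad f_i:=(h'_{i-1}z_{i-1})^{-1}k_i^\sigma h_iz_i.\]
If $\mu\ne0$, then all $h_i,h_i'$ lie in $E$, and $z_{i-1}=z_i$ for even $i$. By \eqref{eq:unique}, $\sigma$ and the tuple $(f_i)$ determine all $h_i,h_i'$ and the $Z^-$-components of the $z_i$. They also determine the $Z^+$-components recursively, starting from $z_0\in Z^-$. This gives the bound on the number of terms.

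Define an operator $X$ on $\ell^2(Z)$ by $X(z,z'):=\widehat{Y_1}(z^{-1}vz')$. Then $X^*(z,z')=\widehat{Y_1^*}(z^{-1}v^{-1}z')$. In the terms with $\sigma=\id$ and all $h_i=h_i'=e$, each even index contributes $\widehat{y_\beta}(g_\beta)$ or its complex conjugate. The sum of their coefficients therefore has modulus
\[|\widehat{y_\beta}(g_\beta)|^m\sum_{z\in Z^-}(XX^*)^{m/2}(z,z).\]
By positivity and Jensen's inequality, the last sum is at least
\[\big((XX^*)(e,e)\big)^{m/2}\ge|X(e,z_*)|^m=|\widehat{y_\beta}(g_\beta)|^m.\qedhere\]
\end{proof}

\section{Absence of proper irreducible subfactors}\label{section:main}
We need the following form of the standard averaging argument for irreducible subfactors (cf.~\cite{Pop81}).

\begin{Lem}\label{Lem:average}
Let $N\subset L(G)$ be irreducible, let $E\subset G$ be finite, and let $\kappa>0$. There is a random unitary $w\in N$, taking finitely many values, such that
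\[\|\mathbb E(whw^*)\|_2\le\kappa\quad(h\in E\setminus\{e\}),\qquad
\mathbb E|\tau(wx)|\le\kappa\|x\|_2\quad(x\in L(G)).\]
\end{Lem}
\begin{proof}
Consider the closed convex hull of the tuples $(whw^*)_{h\in E\setminus\{e\}}$ in a direct sum of copies of $\ell^2(G)$, where $w$ runs over the unitaries of $N$. Its element of least norm has entries in $N'\cap L(G)=\C$. These entries have trace zero, so they vanish. Hence some finitely valued random unitary $w'$ has the first property.

Being irreducible in a type II$_1$ factor, $N$ is of type II$_1$. So it contains a unitary $s$ with $\tau(s^j)=0$ for $j\ne0$. Put $w:=s^jw'$, where $j$ is independent of $w'$ and uniformly distributed on $\{1,\dots,l\}$, with $l\ge\kappa^{-2}$. The first property is preserved. For fixed $w'$, the unitaries $s^jw'$ are orthonormal, so the second property follows from the inequalities of Bessel and Cauchy--Schwarz.
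\end{proof}

\begin{Thm}\label{Thm:main}
Let $G$ be the group constructed in Section \ref{section:group}. If $N\subset L(G)$ is a von Neumann subalgebra with $N'\cap L(G)=\C$, then $N=L(G)$.
\end{Thm}
\begin{proof}
Suppose that $N\ne L(G)$. Using the trace preserving conditional expectation onto $N$, choose a non-zero contraction $\zeta\in L(G)$ with $\tau(\zeta x)=0$ for all $x\in N$. We will obtain incompatible upper and lower bounds for $\Phi$. The order of the choices below is important.

{\it Step 1: coarse approximations.}
For a limit ordinal $\beta$, the non-scalar element $x_\beta$ commutes with $L(D_\beta)$. Hence $N\not\subset L(D_\beta)$. Choose a contraction $y_\beta\in N$ and $g_\beta\in\supp y_\beta\setminus D_\beta$. There are $\lambda>0$ and a stationary set $S$ of limit ordinals such that $|\widehat{y_\beta}(g_\beta)|\ge2\lambda$ for $\beta\in S$. Fix $0<\delta<\lambda$ with
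\begin{equation}\label{eq:delta}
8m^2\delta<\tfrac12\lambda^{2m}\|\zeta\|_2^2.
\end{equation}
By Kaplansky's density theorem, there are contractions $y'_\beta\in\mathbb Q(i)[G]$ with $\|y_\beta-y'_\beta\|_2<\delta$. In particular, $|\widehat{y'_\beta}(g_\beta)|\ge\lambda$.

Each finite set $E_\beta(y'_\beta)$ lies in $G_\alpha$ for some $\alpha<\beta$. So we may shrink $S$ so that $E:=E_\beta(y'_\beta)$ and $T:=2m|\supp y'_\beta|^{2m}$ do not depend on $\beta$. Fix $\kappa>0$ with
\begin{equation}\label{eq:kappa}
(T+4mT+8m)\kappa<\tfrac12\lambda^{2m}\|\zeta\|_2^2.
\end{equation}

{\it Step 2: random unitaries and fine approximations.}
Let $w_0,\dots,w_{2m}$ be independent copies of the random unitary given by Lemma \ref{Lem:average} for $E$ and $\kappa$, defined on a finite probability space. Put
\[\eta_i:=w_i\quad(1\le i<2m),\qquad\eta_{2m}:=w_0^*\zeta w_{2m}.\]
At each sample point, choose contractions $\theta_i\in\C[G]$ with $\|\theta_i-\eta_i\|_2<\kappa$. Then fix $0<\varepsilon<\min\{\delta,\kappa\}$ such that, at every sample point,
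\begin{equation}\label{eq:epsilon}
\varepsilon\prod_{i=1}^{2m}\sum_{g\in G}|\widehat{\theta_i}(g)|\le\kappa.
\end{equation}
At each sample point, choose contractions $\eta_i''\in\C[G]$ with $\|\eta_i''-\eta_i\|_2<\varepsilon$. For each $\beta\in S$, choose a contraction $y''_\beta\in\mathbb Q(i)[G]$ with $\|y''_\beta-y_\beta\|_2<\varepsilon$.

After shrinking $S$, take a uniform family for which $(g_\beta)$, $y'=(y'_\beta)$ and $y''=(y''_\beta)$ are compatible, and for which the finitely many elements $\theta_i,\eta_i''$ lie in $\C[C]$. We use the notation of Section \ref{section:switch} for this family.

{\it Step 3: the upper bound.}
Fix a sample point, and put $W:=Y_1''\eta_1''\cdots Y_{2m}''\eta_{2m}''\in\C[\Gamma]$. Let $\beta<\beta'$ be in $S$. In the product $\pi_{\beta,\beta'}(W)$, replace $y''_\beta$, $y''_{\beta'}$ and $\eta''_i$ by $y_\beta$, $y_{\beta'}$ and $\eta_i$. The result lies in $N\zeta N$, so it has trace zero. As there are $4m$ factors, all contractions,
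\[|\tau(\pi_{\beta,\beta'}(W))|\le4m\varepsilon.\]
Proposition \ref{Prop:switch} gives $|\tau_t(W)|\le8m\varepsilon$ for every $t\in C^{2m}$. By Lemma \ref{Lem:formula} (1) and \eqref{eq:epsilon},
\[|\Phi(y'',\eta'',\theta)|\le8m\kappa.\]
By Lemma \ref{Lem:formula} (2), replacing $y''$ by $y'$ changes this value by at most $8m^2\delta$. Next, replacing $(\eta'',\theta)$ by $(\eta,\eta)$ changes each matrix entry of each factor $J$ by at most $2\kappa$. Lemma \ref{Lem:formula} (3), applied to $y'$, therefore yields
\begin{equation}\label{eq:upper}
|\Phi(y',\eta,\eta)|\le8m\kappa+8m^2\delta+4mT\kappa
\end{equation}
at every sample point.

{\it Step 4: the lower bound.}
We take the expectation of each of the at most $T$ terms of $\Phi(y',\eta,\eta)$ in Lemma \ref{Lem:formula} (3). All entries of the factors $J$ have modulus at most one.

Let $\sigma\ne\id$. The first factor has the form $\tau(w_1x)$, where $x$ is a contraction that is independent of $w_1$ by \eqref{eq:moves}. So the expectation of the term has modulus at most $\kappa$.

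Let $\sigma=\id$. The $2m$ factors are then independent. They are
\begin{gather*}
\tau(w_ih_i'^{-1}w_i^*\,h_i)\qquad(i<2m),\\
\tau\big(\zeta\,(w_{2m}h_{2m}'^{-1}w_{2m}^*)\,\zeta^*\,(w_0h_{2m}w_0^*)\big).
\end{gather*}
If $(h_i,h_i')\ne(e,e)$, the expectation of the $i$-th factor has modulus at most $\kappa$. This follows from Lemma \ref{Lem:average}, except when $i<2m$ and $h_i'=e$, where the factor is $\tau(h_i)=0$. If all $h_i,h_i'$ are trivial, the product of the factors is $\|\zeta\|_2^2$. By the last assertion of Lemma \ref{Lem:formula} (3),
\[|\mathbb E\,\Phi(y',\eta,\eta)|\ge\lambda^{2m}\|\zeta\|_2^2-T\kappa.\]
Together with \eqref{eq:upper}, this contradicts \eqref{eq:delta} and \eqref{eq:kappa}.
\end{proof}

\begin{Cor}\label{Cor:main}
Take $\Lambda$ to be the free group on two generators. Then $M:=L(G)$ has all the properties stated in Theorem \ref{Thmint:cor}.
\end{Cor}
\begin{proof}
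By Lemma \ref{Lem:basic} (4), $M$ is a type II$_1$ factor of density character $\aleph_1$.

(1): An irreducible subfactor of $M^t$ is of type II$_1$. Amplifying the inclusion by $1/t$ preserves irreducibility and properness, so Theorem \ref{Thm:main} applies.

(2): Since $G$ is not amenable, $M$ is not injective. Thus an injective subalgebra is proper, and hence not irreducible.

(3): We have $(Np)'\cap pMp=p(N'\cap M)p=\C p$, so the claim follows from (1).
\end{proof}

\begin{Rem}
\begin{enumerate}[(1)]
\item Theorem \ref{Thm:main} is a Burnside-type statement: any group of unitaries in $L(G)$ that commutes with no non-scalar element of $L(G)$ spans a weakly dense subspace. It also shows that no non-trivial finite group has an outer action on $L(G)$, since the fixed point algebra would be proper and irreducible.
\item The construction relies on free amalgams. We do not know whether an injective type II$_1$ factor, or a type III factor, can have no proper irreducible subfactors.
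\end{enumerate}
\end{Rem}

\end{document}
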